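\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{indentfirst}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\one}{\mathbf 1}

\title{On the limit laws of cover times of arbitrary trees, and an Ehrhard inequality for Markov chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We determine all the limit laws of concentrated cover times of finite weighted trees, on scales of at least the order of the hitting time. They are exactly the limit laws of maxima of shifted Gaussian free fields on trees. The proof rests on an exact formula for the local times at the cover time in terms of the free field. In particular, every such limit is a convex function of one Gaussian variable. We show that this convexity extends beyond trees: for every finite Markov chain, reversible or not, the time spent at the starting point before covering satisfies Ehrhard's inequality conditionally on the first-entrance tree.
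\end{abstract}

\section{Introduction}
\subsection{The model}
Let $V$ be a nonempty finite set and $o$ an additional state. Let $(X_s)_{s\ge0}$ be an irreducible continuous time Markov chain on $V\cup\{o\}$ with $X_0=o$, jump rates $\mathsf q(x,y)$ and stationary probability $\pi$. Write $H_x$ for the hitting time of $x$. The cover time, the local times and the \emph{excursion time} are
$$T^{cov}=\max_{x\in V}H_x,\qquad L^x(s)=\frac1{\pi(x)}\int_0^s\one_{\{X_u=x\}}du,\qquad t^{cov}=L^o(T^{cov}).$$
The \emph{first-entrance tree} $\mathcal T$ is the spanning tree rooted at $o$ in which the parent $\mathcal T(x)$ of $x\in V$ is the state occupied just before $H_x$.

We call $X$ a \emph{walk on a tree} if the pairs $\{x,y\}$ with $\mathsf q(x,y)>0$ are the edges of a tree. No assumption is made on the shape of the tree or on the rates. Such a chain is reversible. Replace each edge $\{x,y\}$ by a segment whose length is its resistance $1/(\pi(x)\mathsf q(x,y))$. This gives a metric tree $(\mathbf T,d)$ rooted at $o$. Put
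$$|x|=d(o,x),\qquad R=\max_{x\in V}|x|.$$
Since $|x|$ is the commute time between $o$ and $x$, the number $R$ is within a factor $2$ of the largest mean hitting time. Any choice of positive lengths and of a positive probability $\pi$ comes from a walk.

The Gaussian free field (GFF) on $\mathbf T$ is the continuous centered Gaussian process $(\eta_x)_{x\in\mathbf T}$ with
$$\eta_o=0,\qquad \EE(\eta_x-\eta_y)^2=\tfrac12 d(x,y).$$
Its increments on disjoint segments are independent. By a leaf we always mean a leaf other than $o$. For a leaf $x$ we identify the segment $[o,x]$ with $[0,|x|]$.

\paragraph{Conventions:}
\begin{enumerate}
\item $\Phi$ is the standard normal distribution function.
\item $f\lesssim g$ means $f\le Cg$ for a universal constant $C$.
\item Along a sequence of trees we often omit the index $n$. The symbols $O_{\PP}(\cdot)$ and $o_{\PP}(\cdot)$ denote bounds in probability as $n\to\infty$.
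\end{enumerate}

\subsection{Main results}
\begin{defn}\label{classes}
\begin{enumerate}
\item Let $\mathcal G$ be the weak closure of the set of laws of
\begin{equation}\label{generator}
\max_x(\eta_x+m_x)-\sum_y\pi(y)\eta_y,
\end{equation}
where $\eta$ is the GFF on a finite tree, $x$ and $y$ range over its vertices, the $m_x$ are real constants and $\pi$ is a probability.
\item A law on $\mathbb R$ is \emph{Gauss-convex} if it is the law of $f(N)$, where $N$ is standard normal and $f:\mathbb R\to\mathbb R$ is convex and nondecreasing.
\end{enumerate}
\end{defn}

By a theorem of Aldous \cite{threshold}, the cover time is concentrated when the hitting times are negligible compared with its mean. Our first result classifies the fluctuations in this regime.

\begin{thm}\label{main}
For a probability measure $\mu$ on $\mathbb R$, the following are equivalent.
\begin{enumerate}
\item There are walks on finite trees with $R_n=o(\EE T_n^{cov})$, and constants $a_n,b_n$ with $\inf_n b_n/R_n>0$, such that
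$$\frac{T_n^{cov}-a_n}{b_n}\overset{d}{\longrightarrow}\mu.$$
\item $\mu\in\mathcal G$.
\end{enumerate}
Every such $\mu$ is Gauss-convex.
\end{thm}

This is deduced from an exact formula. For a leaf $x$, let $\mathcal H_x$ be the set of absolutely continuous nonincreasing functions $h:[0,|x|]\to[0,1]$ with $h(0)=1$. Define
\begin{equation}\label{defA}
A=\max_{x\text{ leaf}}\ \sup_{h\in\mathcal H_x}\left\{\int_{[o,x]}h\,d\eta+\int_0^{|x|}\sqrt{h|h'|}\,ds\right\},
\end{equation}
where $\int_{[o,x]}h\,d\eta$ stands for $h(|x|)\eta_x-\int_0^{|x|}h'(s)\eta_s\,ds$.

\begin{thm}\label{exact}
Every walk on a finite tree can be coupled with the GFF so that
$$t^{cov}=A^2$$
and
$$\EE\left|T^{cov}-\sum_y\pi(y)\left((A-\eta_y)^2-\frac{|y|}2\right)\right|\lesssim R\sqrt{\frac{R}{\EE T^{cov}}}.$$
\end{thm}

Thus on a tree, $\sqrt{t^{cov}}$ is exactly the supremum of a (non-centered) Gaussian process. We have no such formula for a general chain, but its main consequence survives.

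\begin{thm}\label{ehrhard}
For every finite irreducible Markov chain and every tree $\mathbf t$ with $\PP(\mathcal T=\mathbf t)>0$, the function
$$t\longmapsto\Phi^{-1}\big(\PP(t^{cov}\le t\mid\mathcal T=\mathbf t)\big)$$
is concave on $(0,\infty)$. In particular, the law of $t^{cov}$ given $\mathcal T$ is Gauss-convex.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item A nondegenerate Gauss-convex law is unbounded above and has a log-concave distribution function. It is absolutely continuous, apart from a possible atom at the bottom of its support. So lattice laws, such as discretized Gumbel laws, never appear in Theorem \ref{main}, even along subsequences.
\item The choice $h\equiv1$ in \eqref{defA} gives the maximum of the GFF over the leaves. The freedom to let $h$ decrease accounts for the whole difference between $\sqrt{t^{cov}}$ and this maximum, which was observed at second order in \cite{DZ} and \cite{Bai}. Theorem \ref{main} says that the two objects have the same set of limit laws once shifts are allowed. It does not say that they have the same limit along a given sequence of trees.
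\item On a tree, the conditioning in Theorem \ref{ehrhard} is void. It can also be removed on distance-hereditary graphs, see Remark \ref{unconditioned}. We have not been able to remove it for general graphs, even asymptotically, and Theorem \ref{main} is proved only for trees.
\end{enumerate}
\end{rmk}

\subsection{Related works}
On general graphs, Ding, Lee and Peres \cite{DLP} showed that the squared maximum of the GFF gives the order of the cover time. In the concentrated regime it gives the leading constant, by Ding \cite{Ding} for trees and bounded degree graphs and by Zhai \cite{Zhai} in general. The error in these comparisons is of order $\sqrt{R\,\EE T^{cov}}$ in our notation, whereas the fluctuations are often of order $R$.

Finer results on trees have been obtained one family at a time. For the binary tree, the works of Aldous \cite{Aldous}, Ding and Zeitouni \cite{DZ} and Belius, Rosen and Zeitouni \cite{BRZ} led to the randomly shifted Gumbel limit of Cortines, Louidor and Saglietti \cite{CLS} and Dembo, Rosen and Zeitouni \cite{DRZ}. Bai \cite{Bai} found a Gumbel limit for the $\lambda$-biased walk on supercritical Galton-Watson trees with $\lambda>1$, and that paper is the starting point of ours. In both cases the scale of the fluctuations is of order $R_n$, as in Theorem \ref{main}. First order asymptotics for recursive and preferential attachment trees are in \cite{AGM}. Limits outside the concentrated regime are found in \cite{Croydon} and \cite{ACMM}.

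Beyond trees, limit laws are known for instance for tori of dimension at least three \cite{Belius}, and more recently for wired planar domains \cite{LS} and the two-dimensional torus \cite{Zhou,DRZtorus}.

Several of our ingredients come from earlier work. The description of local times on trees by squared Bessel processes is classical, see e.g.\ \cite{Abe}. So is the duality between dimensions $0$ and $2$, see e.g.\ \cite{AHS}. Lemma \ref{golf} is a version of the decomposition of a covering path into a tree, a ``golf sequence'' and a heap of cycles, due to Fredes and Marckert \cite{FM}. Proving Ehrhard's inequality \cite{Ehrhard} by a maximum principle is an idea of Borell \cite{Borell}. The inequality on second differences that we propagate is modeled on the Hessian condition for Lorentzian polynomials \cite{BH}.

\subsection{Proof outline}
On a tree, the square roots of the local times at time $H_x$ solve an equation of Bessel type, for each leaf $x$. We drive all these equations by the same GFF. Solutions do not cross, so the last visited leaf corresponds to the solution which is largest at the root. This gives Theorem \ref{exact}.

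For Theorem \ref{main}, we cut the tree slightly beyond the scale of the fluctuations. Given the part beyond the cut, the cover time is nearly of the form \eqref{generator}. Tightness forces each piece beyond the cut to have a small chance of carrying the maximum. By the Efron-Stein inequality, the conditional law is then nearly deterministic.

For a general chain, $t^{cov}$ given $\mathcal T$ is the time at which a system of internal DLA type fills its last hole. We formulate a lattice version of Ehrhard's inequality and show that the particle dynamics preserves it.

Section \ref{prelim} collects the tools. Section \ref{excursion} treats the excursion time, first on trees and then for general chains. Section \ref{real} passes to the real time and proves Theorem \ref{main}.

\section{Preliminaries}\label{prelim}
\subsection{Gaussian inequalities}
We use the following standard facts, for which see \cite{BLM} and \cite{Ehrhard}.
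\begin{itemize}
\item If a separable Gaussian process, centered or not, has variances at most $s^2$ and a finite supremum, then the supremum has variance at most $s^2$.
\item (Sudakov-Fernique) If $(U_i)$ and $(U'_i)$ are centered Gaussian processes with $\EE(U_i-U_j)^2\le\EE(U'_i-U'_j)^2$ for all $i,j$, then $\EE\sup U_i\le\EE\sup U_i'$.
\item (Efron-Stein) If $G$ is a function of independent variables, and $G_j$ is a function of all of them except the $j$-th, then $\Var(G)\le\sum_j\EE(G-G_j)^2$.
\item (Ehrhard) If $Y$ is a convex function of a Gaussian vector, then $t\mapsto\Phi^{-1}(\PP(Y\le t))$ is concave on the set where $\PP(Y\le t)>0$.
\end{itemize}

\begin{lem}\label{closure}
\begin{enumerate}
\item If $t\mapsto\Phi^{-1}(\PP(Y\le t))$ is concave where $\PP(Y\le t)>0$, then $Y$ is Gauss-convex. Every law in $\mathcal G$ is Gauss-convex.
\item $\mathcal G$ is stable under increasing affine maps and under convolution with Gaussian laws.
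\end{enumerate}
\end{lem}
\begin{proof}
We have $Y\overset d=f(N)$ with $f(u)=\inf\{t:\Phi^{-1}(\PP(Y\le t))\ge u\}$, and the hypothesis makes $f$ convex. By Ehrhard's inequality this applies to \eqref{generator}. Under weak convergence, quantile functions converge at the continuity points of the limit, so convexity passes to the limit.

Affine maps are obtained by changing the lengths and the $m_x$. To add an independent Gaussian variable of variance $s^2$, attach to the root an edge of length $2s^2/\epsilon^2$. Give its endpoint mass $\epsilon$ and shift $-\epsilon^{-2}$, multiply the other masses by $1-\epsilon$, and let $\epsilon\to0$.
\end{proof}

Since $\mathcal G$ is closed, one may also allow $m_x=-\infty$ for some $x$ in \eqref{generator}, and maxima over closed subsets of the metric tree.

Let $I=\Phi'\circ\Phi^{-1}$ and $\chi=I'/I$ on $(0,1)$. Then $I'=-\Phi^{-1}$ and $I''=-1/I$. Hence $I$ is concave, and
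\begin{equation}\label{chi}
\chi'=-\chi^2-I^{-2},\qquad \chi(p)\ge-\frac1{1-p},\qquad\lim_{p\to0}\chi(p)=+\infty.
\end{equation}
For a smooth function $G$ with values in $(0,1)$,
\begin{equation}\label{second}
(\Phi^{-1}\circ G)''=\frac{G''-\chi(G)(G')^2}{I(G)}.
\end{equation}

\begin{lem}\label{kappa}
Fix $\bar p\in(0,1)$. For $0<p\le\bar p$ we have $1+\chi(p)(\bar p-p)>0$, and the function
$$\kappa(p)=\frac{\chi(p)}{1+\chi(p)(\bar p-p)}$$
is concave on $(0,\bar p]$, with $\kappa'(p)=-I(p)^{-2}\big(1+\chi(p)(\bar p-p)\big)^{-2}$.
\end{lem}
\begin{proof}
Let $\ell(p)=I(p)+I'(p)(\bar p-p)$. By concavity, $\ell\ge I(\bar p)>0$. We have $\kappa=I'/\ell$ and $\ell'(p)=I''(p)(\bar p-p)\le0$. Therefore $\kappa'=II''/\ell^2=-1/\ell^2$, which is nonincreasing.
\end{proof}

\subsection{The local times on a tree}
Consider a walk on a tree, and fix a leaf $x$. We build from $\eta$ a continuous field $\rho^x:\mathbf T\to[0,\infty)$ as follows. On $[o,x]$, it is the nonnegative solution of
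\begin{equation}\label{backward}
\rho^x(p)=\eta_x-\eta_p+\int_{[p,x]}\frac{ds}{4\rho^x(s)}.
\end{equation}
Read from $x$ to $o$, this is the equation of a two-dimensional Bessel process divided by $\sqrt2$. It has a unique strong solution, which is positive on $[o,x)$, see \cite[Chapter XI]{RY}. On the branches leaving $[o,x]$, we solve $d\rho^x=-d\eta-ds/(4\rho^x)$ away from $[o,x]$, with absorption at $0$. Therefore
\begin{equation}\label{forward}
\rho^x(p)=\rho^x(o)-\eta_p-\int_{[o,p]}\frac{ds}{4\rho^x(s)}\qquad\text{whenever }\rho^x>0\text{ on }[o,p).
\end{equation}
The next lemma is the first Ray-Knight theorem on a tree.

\begin{lem}\label{RK}
As families indexed by the vertices, $(L^y(H_x))_y\overset d=(\rho^x(y)^2)_y$.
\end{lem}
\begin{proof}
For an edge $\{y,z\}$ of length $r$, the jumps from $y$ to $z$ form a Poisson process of rate $1/r$ in the local time at $y$. These processes are independent for distinct oriented edges.

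Suppose that $z$ is farther from $x$ than $y$ is. Removing the edge leaves two components, and the local times at $H_x$ in the component of $x$ depend only on the processes inside that component. Given these, the number of jumps from $y$ to $z$ before $H_x$ is Poisson with mean $L^y(H_x)/r$. The number of jumps from $z$ to $y$ exceeds it by $k=\one_{\{z\in[o,x]\}}$, and the last visit to $z$ ends with such a jump. So $L^z(H_x)$ is the sum of that many exponential variables of mean $r$, and its conditional Laplace transform at $\theta$ is
$$(1+r\theta)^{-k}\exp\left(-\frac{\theta L^y(H_x)}{1+r\theta}\right).$$
This is the transition kernel, over time $r$, of one half of a squared Bessel process of dimension $2k$. By It\^o's formula, $(\rho^x)^2$ has the same transitions.
\end{proof}

\section{Excursion time}\label{excursion}
\subsection{The exact formula on trees}
\begin{lem}\label{variational}
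For every leaf $x$,
$$\rho^x(o)=\sup_{h\in\mathcal H_x}\left\{\int_{[o,x]}h\,d\eta+\int_0^{|x|}\sqrt{h|h'|}\,ds\right\}.$$
Moreover, for every $z\in[o,x]$,
\begin{equation}\label{crude}
0\le\rho^x(z)+\eta_z-\max_{[z,x]}\eta\le\sqrt{d(z,x)}.
\end{equation}
\end{lem}
\begin{proof}
Integrate $d(h\rho^x)$ over $[o,x]$, using \eqref{forward} and $\rho^x(x)=0$. This gives
$$\rho^x(o)=\int_{[o,x]}h\,d\eta+\int_0^{|x|}\left(|h'|\rho^x+\frac h{4\rho^x}\right)ds.$$
The last integrand is at least $\sqrt{h|h'|}$. Equality holds for the function $h(s)=\exp\big(-\int_0^s(2\rho^x)^{-2}\big)$, which belongs to $\mathcal H_x$.

The same formula holds on $[z,x]$. There $\int h\,d\eta$ is the mean of $\eta-\eta_z$ under a probability measure on $[z,x]$, which can be chosen arbitrarily close to any Dirac mass. The second integral lies between $0$ and $\sqrt{d(z,x)}$, by the Cauchy-Schwarz inequality. This proves \eqref{crude}.
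\end{proof}

In particular $A=\max_x\rho^x(o)$. Since $0\le h\le1$, we also have
\begin{equation}\label{basicA}
A\ge\max_{\mathbf T}\eta,\qquad\Var(A)\le R/2.
\end{equation}

\begin{prop}\label{RKcover}
Almost surely, a unique leaf $x^*$ maximizes $\rho^x(o)$. The field $\rho=\rho^{x^*}$ is positive on $\mathbf T\setminus\{x^*\}$, and
$$\big(X_{T^{cov}},(L^y(T^{cov}))_y\big)\overset d=\big(x^*,(\rho(y)^2)_y\big).$$
\end{prop}
\begin{proof}
Let $E_x$ be the event that $\rho^x(y)>0$ for every vertex $y\ne x$. Since $0$ is absorbing off $[o,x]$, this means that $\rho^x>0$ on $\mathbf T\setminus\{x\}$. The last visited vertex is a leaf, and it equals $x$ exactly when $L^y(H_x)>0$ for all $y\ne x$. By Lemma \ref{RK}, for bounded measurable $f$,
\begin{equation}\label{pivot}
\EE\big[f((L^y(T^{cov}))_y);X_{T^{cov}}=x\big]=\EE\big[f((\rho^x(y)^2)_y);E_x\big].
\end{equation}
In particular $\sum_x\PP(E_x)=1$.

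Suppose that $E_x$ holds, and let $x'\ne x$ be a leaf. Both $\rho^x$ and $\rho^{x'}$ are positive on $[o,x')$. By \eqref{forward}, their difference $D$ satisfies $D'=D/(4\rho^x\rho^{x'})$ there, so its sign is constant. As $D(x')=\rho^x(x')>0$, we get $\rho^x(o)>\rho^{x'}(o)$. Thus on $E_x$ the leaf $x$ is the unique maximizer. The events $E_x$ are therefore disjoint, exactly one of them occurs almost surely, and \eqref{pivot} gives the claim.
\end{proof}

From now on we couple a walk on a tree with $\eta$ so that $L^y(T^{cov})=\rho(y)^2$ at all vertices. Then $t^{cov}=A^2$, which is the first assertion of Theorem \ref{exact}.

\subsection{General chains and internal DLA}
Let $P$ be a Markov kernel from $V$ to $V\cup\{o\}$ with $P(x,x)=0$, under which $o$ is accessible from every state. A \emph{configuration} is an element $\zeta\in\{-1,0,1,\dots\}^V$. A site with $\zeta_x=-1$ is a \emph{hole}, and a site with $\zeta_x\ge1$ carries $\zeta_x$ particles. Write $|\zeta|=\sum_x\zeta_x$, let $(e_x)_{x\in V}$ be the unit vectors, and put $e_o=0$.

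A site with $\zeta_x\ge1$ may \emph{topple}, which changes $\zeta$ to $\zeta-e_x+e_y$ with probability $P(x,y)$. Thus a particle walks until it fills a hole or reaches $o$. After finitely many topplings no particle is left, and the law of the final configuration does not depend on the order of the topplings \cite{DF}. Let
$$F(\zeta)=\PP(\text{starting from $\zeta$, no hole is left at the end}).$$

In the next lemma, $P$ is the time reversal of the jump chain of $X$. For a spanning tree $\mathbf t$ rooted at $o$, let $\zeta^{\mathbf t}_x$ be the number of children of $x\in V$ minus one. Let $K$ be the least $k$ such that the first $k$ excursions of $X$ from $o$ cover $V$.

\begin{lem}\label{golf}
If $\PP(\mathcal T=\mathbf t)>0$ and $x_1,x_2,\dots$ are independent with law $P(o,\cdot)$, then for all $k\ge0$,
$$\PP(K\le k\mid\mathcal T=\mathbf t)=\EE F(\zeta^{\mathbf t}+e_{x_1}+\dots+e_{x_k}).$$
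\end{lem}
\begin{proof}
Consider families $w=(w_x)_{x\in V}$ of finite words in the alphabet $V\cup\{o\}$. The weight of $w$ is the product of $P(x,y)$ over all $x$ and all letters $y$ of $w_x$. Call $w$ \emph{balanced} for $\zeta$ if, for every $x\in V$,
$$\text{length of }w_x=\zeta_x+\text{number of occurrences of $x$ in $w$}.$$
Let $Z(\zeta)\in[0,\infty]$ be the total weight of the families balanced for $\zeta$.

If $\zeta_x\ge1$, then $w_x$ is not empty. Deleting its first letter $y$ gives an arbitrary family balanced for $\zeta-e_x+e_y$. Repeat this, choosing $x$ by a fixed rule, until a configuration $\zeta'\le0$ is reached. Summing the balance equations shows that $|\zeta'|$ is the number of remaining letters $o$, so $\zeta'=0$. Hence balanced families correspond, bijectively and with the same weights, to pairs formed by a run of topplings that ends at $0$ and a family balanced for $0$. That is,
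\begin{equation}\label{ZF}
Z(\zeta)=F(\zeta)Z(0).
\end{equation}

Now read the first $k$ excursions of the jump chain backwards. They become $k$ independent excursions of $P$. The event $\{K\le k,\mathcal T=\mathbf t\}$ becomes the event that every $x\in V$ is visited and that its last exit leads to $\mathbf t(x)$. Fix the first steps $x_1,\dots,x_k$ of these excursions, and list at each $x\in V$ the successive destinations of the exits from $x$. On this event, the list at $x$ is a word $w_x$ followed by the letter $\mathbf t(x)$, where $w$ is balanced for $\zeta^{\mathbf t}+\sum_ie_{x_i}$. The lists determine the excursions.

Conversely, given such lists, start walkers from $x_1,\dots,x_k$ in turn and let them read the lists. By the balance equations no walker finds an exhausted list, so all of them reach $o$. For every $x\in V$, the number of unread letters in the list at $x$ then equals the number of unread occurrences of $x$. Summing over $x$, no unread letter is $o$. So if the list at $x$ is not exhausted, then $\mathbf t(x)\ne o$ and the list at $\mathbf t(x)$ is not exhausted. Since $\mathbf t$ is a tree, all the lists are exhausted.

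Together with \eqref{ZF}, this bijection gives
$$\PP(K\le k,\mathcal T=\mathbf t)=Z(0)\prod_{x\in V}P(x,\mathbf t(x))\cdot\EE F(\zeta^{\mathbf t}+e_{x_1}+\dots+e_{x_k}).$$
By irreducibility, the expectation tends to $1$ as $k\to\infty$. The factor in front of it therefore equals $\PP(\mathcal T=\mathbf t)$.
\end{proof}

\subsection{A lattice Ehrhard inequality}
We return to an arbitrary kernel $P$ as above. For a function $f$ of the configuration, let $D_uf(\zeta)=f(\zeta+e_u)-f(\zeta)$. Write $\nabla f=(D_uf)_{u\in V}$ and $\nabla^2f=(D_uD_vf)_{u,v\in V}$. Where $0<f<1$, define the symmetric matrix
$$Q[f]=\nabla^2f-\chi(f)\,\nabla f\,(\nabla f)^{\mathsf T}.$$

\begin{prop}\label{lattice}
$Q[F](\zeta)$ is negative semidefinite whenever $0<F(\zeta)<1$.
\end{prop}

We approximate $F$ by a semigroup. Fix $\epsilon\in(0,\frac12)$. There is a strictly increasing $\psi:\mathbb Z\to(0,1)$ with $|\psi(j)-\one_{\{j\ge0\}}|\le\epsilon$ and
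\begin{equation}\label{psi}
\psi(j+2)-2\psi(j+1)+\psi(j)\le\chi(\psi(j))\,(\psi(j+1)-\psi(j))^2,\qquad j\in\mathbb Z.
\end{equation}
Indeed, for $j\ge0$ take $\psi(j)=1-\epsilon^{j+1}$ and use the lower bound in \eqref{chi}. Then choose $\psi(-1),\psi(-2),\dots$ successively small enough, using the limit in \eqref{chi}.

Let each site $x$ topple at rate $\zeta_x^+$. The generator of this process $(\zeta(s))_{s\ge0}$ is $\mathcal L=\sum_x\zeta_x^+\Delta_x$, where
$$\Delta_xf(\zeta)=\sum_yP(x,y)f(\zeta-e_x+e_y)-f(\zeta).$$
Set $F_s(\zeta)=\EE_\zeta\,\psi(|\zeta(s)|)$. Then $\partial_sF_s=\mathcal LF_s$, and $\lim_{s\to\infty}F_s$ is within $\epsilon$ of $F$. The sets $\Omega_N=\{\zeta:|\zeta|\le N\}$ are finite and stable under topplings.

\begin{lem}\label{monotone}
For all $s\ge0$, we have $D_uF_s>0$ for $u\in V$, and $\Delta_xF_s(\zeta)\le0$ whenever $\zeta_x\ge1$.
\end{lem}
\begin{proof}
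Both statements hold at $s=0$. We have
\begin{equation}\label{gradient}
\partial_sD_uF_s=\mathcal LD_uF_s+\one_{\{\zeta_u\ge0\}}\Big(\sum_{y\in V}P(u,y)D_yF_s-D_uF_s\Big).
\end{equation}
If $\zeta_x\ge1$, write $\zeta^y=\zeta-e_x+e_y$. Since $\Delta_x$ and $\Delta_z$ commute,
\begin{align*}
\partial_s\Delta_xF_s(\zeta)={}&\sum_{z\ne x}\zeta_z^+\Delta_z\Delta_xF_s(\zeta)-\zeta_x\Delta_xF_s(\zeta)\\
&+\sum_yP(x,y)\Big((\zeta_x-1)\Delta_xF_s(\zeta^y)+\one_{\{y\in V,\ \zeta_y\ge0\}}\Delta_yF_s(\zeta^y)\Big).
\end{align*}
After expanding $\Delta_z$, every term with a nonzero coefficient has the form $\Delta_uF_s(\zeta')$ with $\zeta'_u\ge1$. So on $\Omega_N$, each of the two displays is a closed finite linear system with nonnegative off-diagonal coefficients. Such a system preserves strict positivity, and it preserves nonpositivity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lattice}]
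It is enough to show that $Q[F_s]\le0$ everywhere, and then to let $s\to\infty$ and $\epsilon\to0$. Fix $N$ and $s_0$, and for $s\le s_0$ let
$$\lambda(s)=\max\big\{\xi^{\mathsf T}Q[F_s](\zeta)\xi:\ \zeta\in\Omega_N,\ \|\xi\|_2=1\big\}.$$
This function is Lipschitz, and $\lambda(0)\le0$ by \eqref{psi}. Suppose that $\lambda=\lambda(s)>0$, and let $(\zeta,\xi)$ attain the maximum. Write $Q=Q[F_s](\zeta)$, so that $Q\xi=\lambda\xi$. By Gronwall's lemma, it suffices to prove
\begin{equation}\label{gronwall}
\xi^{\mathsf T}(\partial_sQ)\xi\le O(\lambda).
\end{equation}
In this proof, the constants in $O(\lambda)$ may depend on $P$, $\psi$, $N$ and $s_0$.

\emph{Step 1: reduction to one jump.} Let $B(u,y)=\one_{\{\zeta_u\ge0\}}(P(u,y)-\one_{\{u=y\}})$ for $u,y\in V$. At the configuration $\zeta$, equation \eqref{gradient} reads $\partial_s\nabla F_s=\mathcal L\nabla F_s+B\nabla F_s$. In the same way,
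$$\partial_s\nabla^2F_s=\mathcal L\nabla^2F_s+B\,\nabla^2F_s+\nabla^2F_s\,B^{\mathsf T}+\Lambda,$$
where $\Lambda$ is diagonal with $\Lambda(u,u)=\one_{\{\zeta_u=-1\}}\Delta_uF_s(\zeta+2e_u)$. Indeed, if $\zeta_u\ge0$, each particle added at $u$ raises the toppling rate of $u$ by one. If $u$ is a hole, only the second added particle does so.

By Lemma \ref{monotone}, $\Lambda\le0$. The terms containing $B$ contribute $BQ+QB^{\mathsf T}$ to $\partial_sQ$, and $\xi^{\mathsf T}(BQ+QB^{\mathsf T})\xi=2\lambda\,\xi^{\mathsf T}B\xi=O(\lambda)$. It remains to treat the terms containing $\mathcal L$. Put
$$p=F_s(\zeta),\qquad g=\xi\cdot\nabla F_s(\zeta),\qquad H=\xi^{\mathsf T}\nabla^2F_s(\zeta)\xi=\chi(p)g^2+\lambda.$$
For $x$ with $\zeta_x\ge1$ and $y\in V\cup\{o\}$, $y\neq x$, let $\tilde p,\tilde g,\tilde H$ be the values of $F_s$, $\xi\cdot\nabla F_s$ and $\xi^{\mathsf T}\nabla^2F_s\,\xi$ at $\tilde\zeta=\zeta-e_x+e_y$. The remaining terms are the sum over $x,y$ of $\zeta_xP(x,y)\Theta$, where
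$$\Theta=\tilde H-H-\chi'(p)(\tilde p-p)g^2-2\chi(p)g(\tilde g-g).$$
We show that $\Theta\le O(\lambda)$ for each pair $x,y$.

\emph{Step 2: a common neighbor.} The two configurations are linked by $\zeta+e_y=\tilde\zeta+e_x$. Let $\bar p$ and $\bar g$ be the values of $F_s$ and $\xi\cdot\nabla F_s$ at this point, and put $\alpha=\bar p-p$ and $\tilde\alpha=\bar p-\tilde p$. By Lemma \ref{monotone} and compactness, $\alpha\ge0$ and $\tilde\alpha$ is bounded away from $0$. Let $\kappa$ be the function of Lemma \ref{kappa} for this $\bar p$.

The coordinate $y$ of the equation $Q\xi=\lambda\xi$ gives
\begin{equation}\label{null}
\bar g=(1+\chi(p)\alpha)g+O(\lambda).
\end{equation}
This also holds for $y=o$, since then $\alpha=0$ and $\bar g=g$.

Next, test the matrix $Q[F_s](\tilde\zeta)$, whose eigenvalues are at most $\lambda$, on the vector $\xi+\theta e_x$. By Lemma \ref{monotone}, $D_xD_xF_s(\tilde\zeta)\ge-\tilde\alpha$. For bounded $\theta$ we obtain
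$$\tilde H\le\chi(\tilde p)(\tilde g+\theta\tilde\alpha)^2+\theta^2\tilde\alpha-2\theta(\bar g-\tilde g)+O(\lambda).$$
Choose $\theta$ so that $\tilde g+\theta\tilde\alpha=\bar g/(1+\chi(\tilde p)\tilde\alpha)$. This $\theta$ is bounded, and the inequality becomes
\begin{equation}\label{schur}
\tilde H\le\kappa(\tilde p)\bar g^2-\frac{(\bar g-\tilde g)^2}{\tilde\alpha}+O(\lambda).
\end{equation}

\emph{Step 3: conclusion.} Abbreviate $\chi=\chi(p)$ and $\chi'=\chi'(p)$. By \eqref{null},
\begin{align*}
-2\chi g(\tilde g-g)&=2\chi g(\bar g-\tilde g)-2\chi^2\alpha g^2+O(\lambda)\\
&\le\frac{(\bar g-\tilde g)^2}{\tilde\alpha}+\chi^2(\tilde\alpha-2\alpha)g^2+O(\lambda).
\end{align*}
Combine this with \eqref{schur}. Using $\tilde p-p=\alpha-\tilde\alpha$ and \eqref{chi}, and then \eqref{null} and the formula for $\kappa'$, we find
\begin{align*}
\Theta&\le\kappa(\tilde p)\bar g^2+\big(\chi^2(\tilde\alpha-2\alpha)-\chi-\chi'\cdot(\tilde p-p)\big)g^2+O(\lambda)\\
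&=\kappa(\tilde p)\bar g^2-\chi\cdot(1+\chi\alpha)g^2+\frac{\tilde p-p}{I(p)^2}g^2+O(\lambda)\\
&=\big(\kappa(\tilde p)-\kappa(p)-\kappa'(p)(\tilde p-p)\big)\bar g^2+O(\lambda).
\end{align*}
The last bracket is nonpositive by Lemma \ref{kappa}. This proves \eqref{gronwall}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ehrhard}]
In the local time at $o$, the excursions start at the points of a Poisson process, of some rate $\beta$, which is independent of the jump chain. Let $\xi=\beta P(o,\cdot)$, and let $\Pi_t$ be a vector of independent Poisson variables with means $(t\xi_x)_{x\in V}$. By Lemma \ref{golf},
$$G(t):=\PP(t^{cov}\le t\mid\mathcal T=\mathbf t)=\EE F(\zeta^{\mathbf t}+\Pi_t).$$
Since $1\le K<\infty$, we have $0<G(t)<1$ for $t>0$.

Fix $t>0$ and put $\widehat F(\zeta)=\EE F(\zeta+\Pi_t)$. For large $n$, add to $V$ a site $*$ which no other site can reach, with $P(*,x)=t\xi_x/n$ for $x\in V$ and the remaining mass sent to $o$. Let $F^{*}$ be the filling probability of the enlarged system. Toppling $*$ first shows that $F^*(\zeta+ne_*)\to\widehat F(\zeta)$ as $n\to\infty$, for every $\zeta$. By Proposition \ref{lattice} for the enlarged system, $Q[\widehat F](\zeta^{\mathbf t})\le0$. Finally,
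$$G'(t)=\xi\cdot\nabla\widehat F(\zeta^{\mathbf t}),\qquad G''(t)=\xi^{\mathsf T}\nabla^2\widehat F(\zeta^{\mathbf t})\xi.$$
The theorem follows from \eqref{second} and Lemma \ref{closure}.
\end{proof}

\begin{rmk}\label{unconditioned}
\begin{enumerate}
\item Suppose that the polynomial $\EE\prod_{x\in V}z_{\mathcal T(x)}$ is a product of linear forms with nonnegative coefficients. Then $\zeta^{\mathcal T}$ is obtained from the configuration $-1$ by adding independent particles. Each of them can be launched from an extra site, as in the proof above, so the unconditioned law of $t^{cov}$ is Gauss-convex. For simple random walk, $\mathcal T$ is a uniform spanning tree, and this factorization holds on distance-hereditary graphs \cite{CPP}.
\item The same proof, started from the configuration $-1$, shows that the filling time of internal DLA with a Poisson source is Gauss-convex for every finite irreducible chain killed at $o$.
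\end{enumerate}
\end{rmk}

\section{From excursion time to real time}\label{real}
In this section $X$ is a walk on a tree, so that $T^{cov}=\sum_y\pi(y)\rho(y)^2$. We write
$$a=\EE A,\qquad\bar\eta=\sum_y\pi(y)\eta_y,\qquad Y=A-\bar\eta,\qquad W=\sum_y\pi(y)(\eta_y-\bar\eta)^2.$$

\begin{lem}\label{error}
For every vertex $y$,
$$\EE\left|(A-\eta_y)^2-\frac{|y|}2-\rho(y)^2\right|\lesssim\frac{R^{3/2}}{a+\sqrt R}.$$
\end{lem}
\begin{proof}
Let $D=\int_{[o,y]}ds/(4\rho)$ and $S=\sqrt R+\max_{[o,y]}|\eta|$. By \eqref{forward}, $\rho(y)=A-\eta_y-D$. So the quantity to be estimated is
$$\mathcal E=2(A-\eta_y)D-D^2-|y|/2.$$

Suppose that $A\ge4S$. As long as $\rho\ge A/2$ along $[o,y]$, equation \eqref{forward} gives $|\rho-A|\le\max_{[o,y]}|\eta|+R/(2A)\le S$. This bound therefore holds on all of $[o,y]$. Hence
$$D\le\frac{S^2}{2A},\qquad\left|D-\frac{|y|}{4A}\right|\le\frac{S^3}{2A^2},$$
and $|\mathcal E|\le3S^3/A$. If $A<4S$, then $0\le\rho(y)\le A-\eta_y\le5S$, and $|\mathcal E|\le25S^2$. In both cases $|\mathcal E|\lesssim S^3/(A+S)$.

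Since $a+\sqrt R\le(A+S)(1+|A-a|/\sqrt R)$, we get
$$|\mathcal E|\lesssim\frac{S^3\,(1+|A-a|/\sqrt R)}{a+\sqrt R}.$$
The lemma follows from the Cauchy-Schwarz inequality, \eqref{basicA} and $\EE S^6\lesssim R^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Sum Lemma \ref{error} against $\pi$, and use $\EE T^{cov}\le\max_y\EE(A-\eta_y)^2\lesssim(a+\sqrt R)^2$.
\end{proof}

Along a sequence of trees with $R=o(\EE T^{cov})$, the last bound gives $R=o(a^2)$. Whenever $R=o(a^2)$, Lemma \ref{error} gives
\begin{equation}\label{expansion}
T^{cov}=Y^2+W-\frac12\sum_y\pi(y)|y|+o_{\PP}(R).
\end{equation}
Let $v$ be a median of $\pi$, that is, a vertex such that every component of $\mathbf T\setminus\{v\}$ has mass at most $\frac12$.

\begin{prop}\label{core}
Consider a sequence of trees with $R=o(a^2)$, and scales $\sigma$ with $R/a=O(\sigma)$ and $\sigma=O(\sqrt R)$. Suppose that $(Y-y_0)/\sigma$ is tight for some constants $y_0$. Then all its subsequential limits belong to $\mathcal G$, and $\Var(\bar\eta-\eta_v)=O(\sigma^2)$.
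\end{prop}
\begin{proof}
Fix a large constant $M$, and set $r=M\sigma^2$ and $\epsilon=M^{-2}$. We let $n\to\infty$ first and $M\to\infty$ afterwards. Let $\mathbf B$ be the closed ball of radius $r$ around $v$. Call the components of $\mathbf T\setminus\mathbf B$ \emph{blocks}. The $j$-th block is attached to $\mathbf B$ at a point $w_j$ with $d(v,w_j)=r$. The increments of $\eta$ on $\mathbf B$ and on the various blocks are independent. Let $\mathcal D$ be the $\sigma$-field generated by the increments on the blocks.

\emph{Step 1: the field is not too high inside the ball.} Let $\mathbf E$ be the set of points of $\mathbf B\setminus[o,v]$ that have a descendant at distance $\epsilon r$. For $p\in\mathbf E$, choose a descendant $p^*$ with $d(v,p^*)=(1+\epsilon)d(v,p)$. Then
$$d(p^*,q^*)\ge(1+\epsilon)d(p,q),\qquad p,q\in\mathbf E.$$
If $p\in[v,q]$ or $q\in[v,p]$, this follows by comparing the distances to $v$. Otherwise it follows because the segments from $v$ to $p^*,q^*$ separate at the same point as the segments from $v$ to $p,q$.

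By the Sudakov-Fernique inequality and \eqref{basicA}, $\EE\sup_{\mathbf E}\eta\le a/\sqrt{1+\epsilon}$. This supremum has variance at most $R$, and $\max_{[o,v]}|\eta|=O_{\PP}(\sqrt R)$. Hence there is $\delta=\delta(M)>0$ such that, with probability tending to one,
\begin{equation}\label{nothigh}
\eta\le(1-2\delta)a\quad\text{on }[o,v]\cup\mathbf E.
\end{equation}

\emph{Step 2: linearization.} For each leaf $x$ we define an approximation $A'_x$ of $\rho^x(o)$. If $[o,x]$ does not meet $\mathbf B$, let $A'_x=\rho^x(o)$. Otherwise, let $w$ be the last point of $[o,x]$ in $\mathbf B$, and distinguish two cases.
\begin{itemize}
\item If $d(w,x)\ge\epsilon r$, let $z=w$ and $A'_x=\eta_z+\rho^x(z)+|v|/(4a)$.
\item If $d(w,x)<\epsilon r$, let $z\in[o,x]$ be the point with $d(z,x)=\min(\epsilon r,|x|)$, and let $A'_x=\max_{[z,x]}\eta+|v|/(4a)$.
\end{itemize}
In both cases, $[o,z]$ consists of a part of $[o,v]$ of length at least $|v|-2r$, followed by a part of $\mathbf E$ of length at most $r$. By \eqref{forward} and \eqref{crude},
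\begin{equation}\label{compare}
0\le\rho^x(o)-A'_x-\left(\int_{[o,z]}\frac{ds}{4\rho^x}-\frac{|v|}{4a}\right)\le\sqrt{\epsilon r}=\frac{\sigma}{\sqrt M}.
\end{equation}

If $\rho^x(o)<A-\sqrt R$, then \eqref{compare} gives $A'_x\le A$ for large $n$. Now suppose that $\rho^x(o)\ge A-\sqrt R$; the following bounds are uniform over such $x$. We have $\rho^x(o)=a+O_{\PP}(\sqrt R)$. As long as $\rho^x\ge\delta a$ along $[o,z]$, the integral in \eqref{forward} is at most $R/(4\delta a)$, so \eqref{nothigh} gives $\rho^x\ge2\delta a-o_{\PP}(a)$. Hence, with probability tending to one, $\rho^x\ge\delta a$ on all of $[o,z]$. By \eqref{forward} again, $\rho^x=a+O_{\PP}(\sqrt R)$ on $[o,z]\cap[o,v]$. Therefore
$$\int_{[o,z]}\frac{ds}{4\rho^x}-\frac{|v|}{4a}=O_{\PP}\left(\frac{R^{3/2}}{a^2}+\frac r{\delta a}\right)=o_{\PP}(\sigma).$$
With $A'=\max_xA'_x$ and $Y'=A'-\bar\eta$, we conclude that
\begin{equation}\label{YY}
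|Y-Y'|\le\sigma/\sqrt M+o_{\PP}(\sigma).
\end{equation}

\emph{Step 3: the conditional law.} By \eqref{backward}, the values of $\rho^x$ on $[z,x]$ depend only on the increments of $\eta$ on $[z,x]$. If $[o,x]$ does not meet $\mathbf B$, it lies in one block, and $\rho^x(o)-\eta_x$ depends only on the increments in that block. So
$$A'-\eta_v=\max\Big(U_0,\ \max_j\,(\eta_{w_j}-\eta_v+m_j)\Big).$$
Here $m_j\in[-\infty,\infty)$ is a function of the increments in the $j$-th block. The term $U_0$ is a constant plus the maximum of $\eta-\eta_v$ over a deterministic closed subset of $\mathbf B$, possibly empty.

Let $\hat y$ be the point of $\mathbf B$ closest to $y$, and let $\Xi=\sum_y\pi(y)(\eta_y-\eta_{\hat y})$. This is a centered Gaussian variable, measurable with respect to $\mathcal D$. We have
$$Y'=U-\Xi,\qquad U=(A'-\eta_v)-\sum_y\pi(y)(\eta_{\hat y}-\eta_v),$$
and the conditional law of $U$ given $\mathcal D$ belongs to $\mathcal G$.

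\emph{Step 4: self-averaging.} Let $J=[y_0-M^{1/4}\sigma,\,y_0+M^{1/4}\sigma]$ and
$$\gamma=3M^{-1/4}+\PP(Y'\notin J).$$
By tightness and \eqref{YY}, $\lim_{M\to\infty}\limsup_{n\to\infty}\gamma=0$.

Let $E_j$ be the event that $A'-\eta_v=\eta_{w_j}-\eta_v+m_j$. The variable $N_j=\eta_{w_j}-\eta_v$ is Gaussian with variance $r/2$. It is independent of the Brownian bridge on $[v,w_j]$ and of all the increments off this segment. Given these, $\bar\eta-\eta_v$ is an affine function of $N_j$ with slope at most $\frac12$, because $v$ is a median. So on $E_j$, the variable $Y'$ coincides with an affine function of $N_j$ with slope at least $\frac12$. Consequently
\begin{equation}\label{spread}
\PP(E_j\mid\mathcal D)\le\frac{2|J|}{\sqrt{3r}}+\PP(Y'\notin J\mid\mathcal D)\le3M^{-1/4}+\PP(Y'\notin J\mid\mathcal D),
\end{equation}
where we bounded the density of $N_j$ by $1/\sqrt{3r}$.

Let $G(u)=\PP(U\le u\mid\mathcal D)$, which is a function of the independent variables $m_j$. Let $G_j(u)$ be the same function with $m_j$ replaced by $-\infty$. Then $G_j(u)-G(u)$ is the conditional probability that the $j$-th term is the only one which makes $U$ exceed $u$. These events are disjoint, and the $j$-th is contained in $E_j$. By the Efron-Stein inequality and \eqref{spread},
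$$\Var\,G(u)\le\EE\sum_j(G_j(u)-G(u))^2\le\EE\max_j\PP(E_j\mid\mathcal D)\le\gamma.$$
The same bound holds for $G(u-)$. Applying it at $\lceil\gamma^{-1/4}\rceil$ equally spaced quantiles of $U$, and using monotonicity, we obtain
$$\EE\sup_u|G(u)-\PP(U\le u)|\lesssim\gamma^{1/4}.$$

By Step 3, the law of $U$ is therefore within Kolmogorov distance $O(\gamma^{1/4})$ of a law in $\mathcal G$. Moreover $\PP(Y'\le u)=\EE G(u+\Xi)$. So the law of $Y'$ is within distance $O(\gamma^{1/4})$ of the convolution of the laws of $U$ and $-\Xi$. By Lemma \ref{closure} and \eqref{YY}, the L\'evy distance from the law of $(Y-y_0)/\sigma$ to the closed set $\mathcal G$ tends to $0$.

Finally, fix $M$ so large that this convolution gives mass at least $\frac12$ to $J$ for all large $n$. This forces $\Var(\Xi)=O(\sigma^2)$, and $\Var(\bar\eta-\eta_v)\le r/2+\Var(\Xi)=O(\sigma^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
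The last assertion is contained in Lemma \ref{closure}.

\emph{(1) implies (2).} Dirac masses belong to $\mathcal G$, so assume that $\mu$ is nondegenerate. Write $b=b_n$ and $\sigma=b/(2a)$, so that $R/a=O(\sigma)$. We have $Y-a=O_{\PP}(\sqrt R)$ and $W=O_{\PP}(R)$. By \eqref{expansion},
\begin{equation}\label{rough}
T^{cov}=a^2+2a(Y-a)+O_{\PP}(R).
\end{equation}
Since $\mu$ is nondegenerate, $\sigma=O(\sqrt R)$. Since $R=O(b)$, there are constants $y_0=a+O(\sqrt R)$ such that $(Y-y_0)/\sigma$ is tight. Thus Proposition \ref{core} applies.

Put $\eta'=\eta-\eta_v$, so that $W=\sum_y\pi(y)(\eta'_y)^2-(\bar\eta-\eta_v)^2$. The covariances of $\eta'$ lie in $[0,R]$, hence
\begin{align*}
\Var\Big(\sum_y\pi(y)(\eta'_y)^2\Big)&=2\sum_{y,z}\pi(y)\pi(z)\,\mathrm{Cov}(\eta'_y,\eta'_z)^2\\
&\le2R\,\Var(\bar\eta-\eta_v)=O(R\sigma^2)=o(b^2).
\end{align*}
Also $(\bar\eta-\eta_v)^2=O_{\PP}(\sigma^2)=o_{\PP}(b)$. So $W$ is deterministic up to $o_{\PP}(b)$. Since $Y^2=y_0^2+2a(Y-y_0)+o_{\PP}(b)$, equation \eqref{expansion} provides constants $c_n$ with
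$$\frac{T^{cov}-c_n}{b}=\frac{Y-y_0}{\sigma}+o_{\PP}(1).$$
Hence $\mu$ is a translate of a subsequential limit of $(Y-y_0)/\sigma$, and $\mu\in\mathcal G$.

\emph{(2) implies (1).} By a diagonal argument, the set of laws for which (1) holds with $b_n\ge R_n$ is weakly closed. So it suffices to obtain the law of \eqref{generator} in this way.

Attach to each vertex $x$ of the tree in \eqref{generator} a number $k_n$ of new leaves, by edges of length $(n+m_x)^2/\log k_n$. On the enlarged tree, take the probability $(1-\frac1n)\pi+\frac1n\,(\text{uniform})$. For the new leaves $\ell$ attached to $x$, the variables $\rho^\ell(x)^2$ are independent and exponential, with mean $(n+m_x)^2/\log k_n$. If $k_n$ grows fast enough, then $R_n$ stays bounded and
$$\max_\ell\rho^\ell(x)=n+m_x+o_{\PP}(1).$$
The leaf with the largest value at $x$ also has the largest value at $o$, because solutions of \eqref{forward} do not cross. For this leaf, $\rho^\ell\ge n-O_{\PP}(1)$ on $[o,x]$, so the integral in \eqref{forward} tends to $0$ there. Hence
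$$A=n+\max_x(\eta_x+m_x)+o_{\PP}(1).$$
In particular $a=n+O(1)$ by \eqref{basicA}, and \eqref{expansion} gives $T_n^{cov}=Y^2+O_{\PP}(1)$. Therefore $\EE T_n^{cov}\to\infty$, and $(T_n^{cov}-n^2)/(2n)$ converges in law to \eqref{generator}.
\end{proof}

\end{document}
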